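# Covariance Completion Is as Hard as Semidefinite Programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given some entries of a covariance matrix, can the others be filled in so that the result is positive semidefinite? This is a special case of semidefinite feasibility, and its complexity is a long-standing open question. We show that the two problems are equivalent under polynomial-time reductions, even when the diagonal entries are 1 and every other given entry is −1/2. The same equivalence holds for Euclidean distance matrix completion, for testing universal rigidity, and for deciding whether the Lovász number of a graph is at most 3. It also holds for deciding whether the maximum likelihood estimator of a Gaussian graphical model exists for a given data set, even when only a perfect matching is missing from the graph. In the proofs, Schur complements of small observed blocks are used to impose constraints on pairs that are never observed together.

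## 1 Introduction

Covariance matrices, Gram matrices and tables of distances are often known only in part. Before estimating the missing entries, one may ask whether any consistent choice exists. Approximate versions of this question can be solved in polynomial time [11]. We study the exact version, with rational input written in binary.

### 1.1 The completion problem

Let $V=\{1,\dots,p\}$, and let $O\subseteq V\times V$ be a symmetric set of *observed* pairs containing the diagonal. Given a symmetric rational array $\Sigma_O=(\Sigma_{ij})_{(i,j)\in O}$, its set of *completions* is
$$\mathcal C(\Sigma_O)=\{S\succeq 0:\ S_O=\Sigma_O\}.$$
The completion problem asks whether this set is nonempty. It is not known to lie in NP, and the same is true of its Euclidean counterpart [14, 15].

Completion looks much simpler than a general semidefinite program. Each unknown occupies a single off-diagonal position, no linear equation ties two unknowns together, and the feasible set is bounded. Does this structure make the problem easier? Does a completable rational matrix have a short rational completion? We answer both questions in the negative.

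### 1.2 Completion in applied contexts

**Graphical models.** The maximum likelihood estimator (MLE) of a Gaussian graphical model exists exactly when the sample covariances on the diagonal and the edges have a positive definite completion [4, 10]. The same condition governs the unpenalized estimator of Vinci, Dasarathy and Allen [22] for variables recorded in separate sessions.

**Distance geometry.** Euclidean completion asks whether given distances can be realized in some dimension. A framework is *universally rigid* if every framework with the same edge lengths, in any dimension, is congruent to it [9].

**Combinatorial optimization.** The Lovász number [16], the vector chromatic number [13] and the max-cut relaxation [8] can be approximated to any precision in polynomial time. Comparing them exactly with a threshold is a separate question.

### 1.3 Related literature

Three lines of work are relevant. The first identifies easy patterns $O$. For chordal patterns it suffices to check the fully observed blocks [10]. Laurent [14] gave polynomial-time algorithms for patterns of bounded fill-in and, in the real number model, for series-parallel patterns. The known hardness results add a constraint on the rank or dimension [5, 19]. They rely on the nonconvexity of that constraint, and do not apply without it.

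The second concerns general semidefinite feasibility. Porkolab and Khachiyan [17] bounded the size of solutions, and Ramana [18] proved an exact theorem of the alternative. The comparison of numbers given by arithmetic circuits (PosSLP) reduces to this problem [20], as do simple stochastic games [3]. To our knowledge, no such reduction to completion was known. Our result is analogous to Itai's theorem that two-commodity flow is as hard as linear programming [12].

The third is Graph Quilting [22], which uses Schur complements in a related way. Its authors observe that a Schur complement attached to a fully observed block is the same in every completion, and they use this to infer structure on unobserved pairs. We choose the blocks ourselves, so as to prescribe that structure. We also use their maximum determinant program, in which unobserved covariances correspond to zeros of the precision matrix.

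### 1.4 Main contributions

Call a decision problem *SDP-complete* if it is equivalent to semidefinite feasibility under polynomial-time many-one reductions.

**Main Result 1 (Completion).** *Positive semidefinite completion, Euclidean distance matrix completion and universal rigidity are SDP-complete.*

Thus completion lies in P, or in NP, if and only if general semidefinite feasibility does. We do not decide whether the latter holds. A polynomial-time algorithm for completion would, in particular, solve PosSLP and simple stochastic games in polynomial time.

**Main Result 2 (Lovász number).** *Deciding whether a graph has Lovász number at most 3 is SDP-complete. So is comparing the max-cut relaxation of an unweighted graph with a rational number.*

These instances contain no numerical data beyond the graph and the threshold.

**Main Result 3 (Existence of the MLE).** *Deciding whether the Gaussian graphical MLE exists for a given data set is SDP-complete, even when the sample covariance of every clique is positive definite.*

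**Organization.** Section 2 gives the basic construction. Section 3 treats prescribed covariances, and Section 4 treats sample covariances. Proofs are in Appendix A, and auxiliary lemmas are in Appendix B.

## 2 Characterization of the Completion Problem

### 2.1 Semidefinite feasibility

An instance of SDP consists of symmetric integer matrices $A_0,\dots,A_m$. It is feasible if
$$A(x):=A_0+x_1A_1+\dots+x_mA_m\succeq0\quad\text{for some }x\in\mathbb R^m.$$
Any finite system of rational linear equations and linear matrix inequalities can be put in this form. We use three published results.

- **(F1)** [17] There is an absolute integer constant $c$ such that every feasible instance of bit length $N\ge2$ has a solution with $\|x\|_\infty\le 2^{2^{N^c}}$.
- **(F2)** [18] From any instance one can compute, in polynomial time, another that is feasible if and only if the first is infeasible.
- **(F3)** [13] Let $H$ be a graph with at least one edge. The Lovász number $\vartheta(\overline H)$ of its complement is the least $k>1$ for which there are unit vectors, indexed by the vertices, with inner product $-1/(k-1)$ on every edge of $H$.

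### 2.2 The challenges of the reduction

Completions are bounded, whereas solutions of SDP may be doubly exponentially large. Repeated squaring, a standard device going back to Khachiyan, removes this difference. Write
$$\mathcal S(A)=\{x\in[-1,1]^m:\ A(x)\succeq0\}.$$

**Lemma 2.1 (Bounded form).** *From an instance $A$ one can compute, in polynomial time, an instance $A'$ such that $A$ is feasible if and only if $\mathcal S(A')\ne\emptyset$.*

Next we remove the coefficients. A *correlation matrix* is a positive semidefinite matrix with unit diagonal. A *four-term equation* on a matrix $Y$ has the form
$$\sigma_1Y_{i_1j_1}+\sigma_2Y_{i_2j_2}+\sigma_3Y_{i_3j_3}+\sigma_4Y_{i_4j_4}=0,\qquad \sigma_k\in\{-1,1\}.\tag{2.1}$$
Repeated entries and diagonal entries are allowed.

**Lemma 2.2 (Four-term form).** *From an instance $A$ one can compute, in polynomial time, a nonempty list of four-term equations and a rational affine map $x\mapsto Y(x)$ into the symmetric $q\times q$ matrices, such that:*

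1. *for every $x$, the matrix $Y(x)$ has unit diagonal, satisfies the equations, and has $x_1,\dots,x_m$ in fixed off-diagonal positions;*
2. *the correlation matrices satisfying the equations are exactly the $Y(x)$ with $x\in\mathcal S(A)$.*

The main difficulty remains. Equation (2.1) relates several unknown entries, while a partial matrix can only fix individual ones.

### 2.3 Our proposed solution

We view a completion as the Gram matrix of a family of vectors, and use the same symbol for a node and its vector.

**Definition 2.1 (Patch).** Given distinct nodes $y_1,\dots,y_4$, called *parents*, and signs $\epsilon_1,\dots,\epsilon_4$, the patch
$$z\leftarrow\tfrac12(\epsilon_1y_1+\epsilon_2y_2+\epsilon_3y_3+\epsilon_4y_4)$$
creates a node $z$ and prescribes the block $\begin{pmatrix}I_4&\epsilon/2\\ \epsilon^T/2&1\end{pmatrix}$ on $y_1,\dots,y_4,z$.

The Schur complement of $I_4$ in this block is $1-4\cdot\frac14=0$. It equals $\|z-\frac12\sum_k\epsilon_ky_k\|^2$, so $z=\frac12\sum_k\epsilon_ky_k$ in every completion. Conversely, if the parents are orthonormal and $z$ is given by this formula, then the block has the prescribed values.

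A patch can only add orthonormal vectors. We therefore make padded copies of the vectors appearing in (2.1), and let the padding cancel every correlation except the four that we want to add.

> **Algorithm 1 (Quilting a system of four-term equations).**
>
> **Input:** $R\ge1$ equations (2.1) on a $q\times q$ matrix.
>
> 1. Create *core* nodes $w_1,\dots,w_q$.
> 2. For each equation, do the following with new nodes. Put $\iota(k)=i_k$ and $\iota(k+4)=j_k$ for $k=1,\dots,4$. Call $s,t\in\{1,\dots,8\}$ *partners* if $|s-t|=4$.
>    - For each $s$, create nodes $f_s,g_{s1},\dots,g_{s8}$ and the patches
>    $$u_s\leftarrow\tfrac12(w_{\iota(s)}+g_{s1}+g_{s2}+g_{s3}),$$
>    $$v_s\leftarrow\tfrac12(u_s+g_{s4}+g_{s5}+g_{s6}),$$
>    $$z_s\leftarrow\tfrac12(v_s+g_{s7}+g_{s8}+f_s).$$
>    - Create the patches
>    $$a\leftarrow\tfrac12(z_1+z_2+z_3+z_4),\qquad b\leftarrow\tfrac12(\sigma_1z_5+\sigma_2z_6+\sigma_3z_7+\sigma_4z_8).$$
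>    - Prescribe 0 on $(a,b)$, and on $(z_s,z_t)$ whenever $s\ne t$ are not partners.
> 3. Call the nodes $w$, $f$, $g$ *generators*. Prescribe 1 on the diagonal and 0 on every pair of distinct generators, with two exceptions. Pairs of core nodes stay unobserved. So do pairs $(f_s,f_t)$ from the same equation with $s,t$ not partners.
>
> **Output:** a partial matrix $\Sigma_O$ on $q+98R$ nodes.

The prescriptions do not conflict. The only nonzero off-diagonal values join a node to one of its parents, and no such pair is prescribed twice.

**Theorem 2.1 (Exact encoding).** *Restriction to the core nodes is a bijection from $\mathcal C(\Sigma_O)$ onto the set of correlation matrices satisfying the input equations. Its inverse is a rational affine map computable in polynomial time.*

## 3 Completion: Population Analysis

### 3.1 Universality

Lemma 2.2 and Theorem 2.1 together show that completion sets are as general as bounded feasible sets of semidefinite programs.

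**Theorem 3.1 (Universality).** *From an instance $A$ one can compute, in polynomial time, a partial matrix $\Sigma_O$ and $m$ unobserved positions, such that reading off these positions is a bijection from $\mathcal C(\Sigma_O)$ onto $\mathcal S(A)$. The inverse is a rational affine map computable in polynomial time. The matrix $\Sigma_O$ has unit diagonal, its other entries lie in $\{0,\pm\frac12\}$, and at least one of them is 0.*

### 3.2 Special case of a single correlation value

For a graph $H=(V,E)$, let $\Sigma^H$ be the partial matrix with unit diagonal and value $-\frac12$ on the edges. The max-cut relaxation is
$$\mathrm{sdp}(H)=\max\Big\{\sum_{uv\in E}\tfrac12\big(1-\langle\phi_u,\phi_v\rangle\big):\ \|\phi_u\|=1\text{ for all }u\Big\}.$$

**Theorem 3.2 (One value suffices).** *From a partial matrix $\Sigma_O$ with entries as in Theorem 3.1, one can compute in polynomial time a simple graph $H$ of maximum degree at most 18 for which the following are equivalent:*

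1. *$\Sigma_O$ has a completion;*
2. *$\Sigma^H$ has a completion;*
3. *$\vartheta(\overline H)\le3$;*
4. *$H$ is vector 3-colorable, that is, it admits unit vectors with inner product at most $-\frac12$ on every edge;*
5. *$\mathrm{sdp}(H)\ge\frac34|E|$.*

The proof replaces each observed entry by a 20-vertex graph that has a unique vector 3-coloring up to isometry. Such graphs are studied systematically in [7].

**Corollary 3.1 (SDP-completeness).** *Positive semidefinite completion and Euclidean distance matrix completion are SDP-complete. Each of the properties 2–5 of a graph $H$ is SDP-complete, even for maximum degree at most 18.*

The construction also has consequences that involve no complexity assumption.

**Corollary 3.2 (Arithmetic of completions).**

1. *Some rational partial matrix has a completion but no rational completion.*
2. *For every $K\ge1$ there is a partial matrix of order $K^{O(1)}$, with entries in $\{0,\pm\frac12,1\}$, whose only completion is rational and has an entry equal to $2^{-2^K}$.*
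3. *For every $K\ge1$ there is a graph $H$ on $n=K^{O(1)}$ vertices with $3<\vartheta(\overline H)\le3+16n\,2^{-2^K}$.*

Here $K^{O(1)}$ means bounded by a fixed polynomial in $K$. By parts 1 and 2, a completion written in binary cannot serve as a certificate for membership in NP. By part 3, polynomially many digits of the Lovász number do not determine whether it equals 3.

### 3.3 Uniqueness of the completion

When a completion is supplied, one may ask whether it is the only one.

**Theorem 3.3 (Universal rigidity).** *Deciding whether a framework with rational coordinates is universally rigid is SDP-complete.*

## 4 Completion: Finite Sample Analysis

The instances above contain singular observed blocks. We now show that the difficulty persists for sample covariances whose observed blocks are all nonsingular.

### 4.1 The estimator

Let $X$ be a rational data matrix with $n$ rows, and put $\hat\Sigma=X^TX/n$. The MLE of the centered Gaussian graphical model with pattern $O$ solves
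$$\max_{\Theta\succ0,\ \Theta_{O^c}=0}\ \log\det\Theta-\sum_{(i,j)\in O}\Theta_{ij}\hat\Sigma_{ij}.\tag{4.1}$$
This is the maximum determinant program of [22], applied to $\hat\Sigma_O$. The following criterion is standard [2, 4, 21].

**Lemma 4.1 (Existence criterion).** *The following are equivalent:*

1. *the maximum in (4.1) is attained;*
2. *$\hat\Sigma_O$ has a positive definite completion;*
3. *there is no nonzero $\Omega\succeq0$ with $\Omega_{O^c}=0$ and $X\Omega=0$.*

### 4.2 Main theorem

**Theorem 4.1 (Existence of the MLE).** *Given $X$ and $O$, deciding whether the maximum in (4.1) is attained is SDP-complete. So is deciding whether a rational partial matrix has a positive definite completion. Both statements remain true when the unobserved pairs form a perfect matching and every fully observed principal block is positive definite.*

The proof chooses the data so that the matrices $\Omega$ in Lemma 4.1 correspond to the completions of another partial matrix. It uses the Gale transform description of stress matrices, as in Alfakih [1].

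## 5 Discussion

Exact covariance completion has the full complexity of semidefinite feasibility. This is so for patterns of bounded degree and, in the positive definite case, for patterns missing one entry per row. In particular, the Euclidean and semidefinite completion problems reduce to each other in polynomial time.

These results concern exact decisions in the worst case. They do not affect approximation algorithms, or penalized estimators such as that of [22]. The data in Theorem 4.1 are specially chosen, so the theorem does not determine the complexity of maximum likelihood thresholds [2], which concern generic data. The reductions also leave open the case of patterns with bounded treewidth.

## Appendix A: Proofs of Main Results

### A.1 Characterization of the completion problem

**Proof of Lemma 2.1 (Bounded form).** Let $K=N^c$, with $N$ and $c$ as in (F1). The new variables are $t_0,\dots,t_K$ and $y_1,\dots,y_m$. The constraints are
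$$t_0\ge\tfrac12,\qquad\begin{pmatrix}1&t_{j-1}\\t_{j-1}&t_j\end{pmatrix}\succeq0\quad(1\le j\le K),\tag{A.1}$$
together with $t_KA_0+\sum_iy_iA_i\succeq0$.

By (A.1), $t_j\ge2^{-2^j}>0$. Hence any solution gives the solution $x=y/t_K$ of $A$. Conversely, let $x$ be a solution as in (F1). Then $t_j=2^{-2^j}$ and $y=t_Kx$ satisfy the new constraints, with all coordinates in $[-1,1]$. ∎

**Proof of Lemma 2.2 (Four-term form).** Let $L$ be one plus the sum of the absolute values of all entries of $A_0,\dots,A_m$. Put $\bar A=A(x)/L$ and $D=I-\mathrm{Diag}(\bar A)$, where $\mathrm{Diag}$ keeps only the diagonal. Define
$$W(x)=\begin{pmatrix}D+\bar A&D-\bar A\\D-\bar A&D+\bar A\end{pmatrix}.$$
This matrix has unit diagonal and is orthogonally similar to $2D\oplus2\bar A$. For $x\in[-1,1]^m$ we have $D\succeq0$, so $W(x)\succeq0$ if and only if $A(x)\succeq0$.

The matrix $Y$ will have one main diagonal block, of the same order as $W$, and a number of $2\times2$ diagonal blocks called *cells*. The *value* of a cell is its off-diagonal entry. Each entry $y$ outside these blocks is set to zero by the equation $y+y+y+y=0$. The first $m$ cells hold $x_1,\dots,x_m$.

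Given entries $y,y'$ and signs $\sigma,\sigma'$, we may create a cell with value $y''$ and impose
$$\sigma y+\sigma'y'-y''-y''=0.$$
Then $y''$ is the signed average $(\sigma y+\sigma'y')/2$. Averaging an entry with its negative gives a cell of value 0. Averaging an entry with that cell halves it.

We must force the main block to equal $W(x)$. For each of its off-diagonal entries, this is an equation $\sum_k\beta_ky_k=0$ with integer coefficients of polynomial bit length. The $y_k$ are entries of $Y$, with a diagonal entry supplying the constant 1.

Expand the coefficients in binary and pad with zero terms. The left side becomes
$$\sum_{r=1}^{2^h}\sigma_r2^{e_r}y_{k_r},$$
where $h\ge1$ and the number of terms is polynomial. Let $e=\max_re_r$. Halve $y_{k_r}$ exactly $e-e_r$ times. Then combine the results along a binary tree of averages of depth $h$, applying the signs $\sigma_r$ at the leaves. The last cell has value $2^{-e-h}\sum_k\beta_ky_k$, and one further equation sets it to zero.

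Among symmetric matrices with unit diagonal, these equations have exactly one solution $Y(x)$ for each $x$, and it is rational and affine in $x$. This proves part 1.

If $Y(x)\succeq0$, the first $m$ cells give $x\in[-1,1]^m$, and the main block gives $A(x)\succeq0$. Conversely, let $x\in\mathcal S(A)$. Then $W(x)$ is a correlation matrix, so its entries lie in $[-1,1]$. Signed averages stay in this interval, so all cells are positive semidefinite. This proves part 2. ∎

**Proof of Theorem 2.1 (Exact encoding).** Take a completion, let $Y$ be its core block, and fix an equation. The patches give
$$z_s=\tfrac18w_{\iota(s)}+\tfrac12f_s+h_s,\qquad h_s\in\mathrm{span}(g_{s1},\dots,g_{s8}).$$
By step 3 of the algorithm, for $s\ne t$,
$$\langle z_s,z_t\rangle=\tfrac1{64}Y_{\iota(s)\iota(t)}+\tfrac14\langle f_s,f_t\rangle.\tag{A.2}$$
If $s,t$ are not partners, the left side is prescribed to be 0, and so
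$$\langle f_s,f_t\rangle=-\tfrac1{16}Y_{\iota(s)\iota(t)}.\tag{A.3}$$
If they are partners, then $\langle f_s,f_t\rangle=0$. Therefore
$$\langle a,b\rangle=\tfrac14\sum_{k=1}^4\sigma_k\langle z_k,z_{k+4}\rangle=\tfrac1{256}\sum_{k=1}^4\sigma_kY_{i_kj_k}.\tag{A.4}$$
Since $\langle a,b\rangle=0$, the matrix $Y$ satisfies the equation.

By (A.3), the Gram matrix of the generators is a rational affine function of $Y$. Every other node is a fixed rational combination of generators. Hence the whole completion is a rational affine function of $Y$, computable in polynomial time. In particular, restriction is injective.

Conversely, let $Y$ be a correlation matrix satisfying the equations. Define a matrix on the generators using $Y$, (A.3) and step 3. It is the direct sum of $Y$, an identity matrix, and one $8\times8$ block on the nodes $f_s$ for each equation. Each such block has unit diagonal and off-diagonal absolute row sums at most $6/16$, so it is positive definite. The generators can therefore be realized by vectors.

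Define the remaining vectors by the patch formulas. The parents of $u_s$, then of $v_s$, then of $z_s$ are orthonormal, so these patches have the prescribed values. Equations (A.2) and (A.3) give $\langle z_s,z_t\rangle=0$ for distinct non-partners. Thus the parents of $a$ are orthonormal, as are those of $b$. Finally, (A.4) gives $\langle a,b\rangle=0$. The Gram matrix of all these vectors is a completion with core block $Y$. ∎

### A.2 Population analysis

**Proof of Theorem 3.1 (Universality).** Apply Algorithm 1 to the equations of Lemma 2.2, and compose the bijection of Theorem 2.1 with $Y(x)\mapsto x$. The positions holding $x_1,\dots,x_m$ are pairs of core nodes, so they are unobserved. Each pair $(a,b)$ is an observed zero. ∎

**Proof of Theorem 3.2 (One value suffices).** We first form a system of *links*, each joining two vertices and carrying a value. If node $i$ lies in $d_i\ge1$ observed off-diagonal pairs, replace it by a path on $2d_i-1$ vertices whose links have value $-1$. Assign the $d_i$ odd-numbered vertices of this path to those pairs. For each observed pair $\{i,j\}$, join its two assigned vertices by a link of value $\Sigma_{ij}$. Nodes with $d_i=0$ can be dropped.

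Unit vectors with inner product $-1$ are opposite. Hence unit vectors realizing all link values exist if and only if $\Sigma_O$ has a completion.

Let $\Gamma$ be the graph of Lemma B.1. For each link, take a new copy of $\Gamma$. Identify the ends of the link with two vertices of the copy whose standard vectors have inner product equal to the link value. Let $H$ be the union of the copies.

Two copies share at most one vertex, and each vertex lies in at most three copies. Thus $H$ is simple and has maximum degree at most 18. Its edges are partitioned by the distinguished triangles of the copies.

*1 ⇒ 2.* Choose unit vectors realizing the links. For each link, embed the standard vectors of $\Gamma$ isometrically, in a larger space if necessary, so that they agree with the vectors at its two ends.

*2 ⇒ 3 ⇒ 4.* Both implications follow from (F3).

*4 ⇒ 5.* Every edge contributes at least $3/4$.

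*5 ⇒ 1.* A triangle $\{u,v,w\}$ contributes
$$\tfrac94-\tfrac14\|\phi_u+\phi_v+\phi_w\|^2$$
to the objective. There are $|E|/3$ distinguished triangles, so property 5 forces the optimal vectors to sum to zero on each of them. By Lemma B.1, they realize every link value. ∎

**Proof of Corollary 3.1 (SDP-completeness).** Each problem asks for a positive semidefinite Gram matrix subject to rational linear constraints, so each reduces to SDP. For property 3, the constraints say that the diagonal is 1 and that all edge entries equal a common number at most $-\frac12$.

Lemma 2.1 and Theorems 3.1 and 3.2 reduce SDP to each of properties 2–5, and hence to completion. For the Euclidean problem we use the usual cone construction [6]. Add a vertex at squared distance 1 from all others, and prescribe squared distance 3 on the edges of $H$. Placing the new vertex at the origin shows that these distances are realizable if and only if $\Sigma^H$ has a completion. ∎

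**Proof of Corollary 3.2 (Arithmetic of completions).**

*Part 1.* Apply Theorem 3.1 to
$$\begin{pmatrix}2&2x\\2x&1\end{pmatrix}\succeq0,\qquad\begin{pmatrix}2x&1\\1&x\end{pmatrix}\succeq0.$$
The only solution is $x=1/\sqrt2$.

*Part 2.* To (A.1), add the constraints
$$s_0\ge2t_K,\qquad\begin{pmatrix}t_K&s_{j-1}\\s_{j-1}&s_j\end{pmatrix}\succeq0\quad(1\le j\le K).$$
Then $t_K\ge2^{-2^K}$ and $s_j/t_K\ge2^{2^j}$. In the unit cube we have $s_K\le1$, which forces equality throughout. So there is exactly one solution in the cube, it is rational, and it has $t_K=2^{-2^K}$. Apply Theorem 3.1.

*Part 3.* Let $A$ consist of (A.1) and $-t_K\ge0$. Let $H$ be the graph obtained from Theorems 3.1 and 3.2, and let $n$ be its order. Since $A$ is infeasible, $\vartheta(\overline H)>3$.

Put $\varepsilon=2^{-2^K}\le\frac14$, and let $x$ be the point $t_j=2^{-2^j}$. Then $A(x)\succeq-\varepsilon I$, and so $W(x)\succeq-2\varepsilon I$. All entries of $W(x)$, and hence all cell values, have absolute value at most $1+2\varepsilon$. Thus $Y(x)\succeq-2\varepsilon I$.

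Now repeat the converse part of the proof of Theorem 2.1, using the possibly indefinite bilinear form defined by $Y(x)$ on the core. The blocks on the nodes $f_s$ remain positive definite, since $6(1+2\varepsilon)/16<1$. All prescribed entries are still attained, since their verification used only bilinearity and the four-term equations. Each node is a combination of generators whose core coefficients have $\ell_1$-norm at most 1.

Assign these combinations, with alternating signs, to the path vertices of $H$. In each copy of $\Gamma$, write every other standard vector as $\alpha u+\beta v+r$, where $u,v$ are the ends of the link and $r$ is orthogonal to both. We can take $|\alpha|+|\beta|\le2$. Indeed, if the link value lies in $\{0,\pm\frac12\}$, then $\alpha^2+\beta^2\le2$. If it is $-1$, take $\beta=0$. Use the same expressions for the vertices of $H$, placing the components $r$ of each copy in a new orthogonal Euclidean summand.

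The resulting matrix $B$ of inner products has unit diagonal and equals $-\frac12$ on the edges. It has the form $B=CY(x)C^T+P$, where $P\succeq0$ and every row of $C$ has $\ell_1$-norm at most 2. Hence $\|C\|^2\le4n$, and $B\succeq-\delta I$ with $\delta=8n\varepsilon$. The correlation matrix $(B+\delta I)/(1+\delta)$ equals $-1/(2+2\delta)$ on the edges. By (F3), $\vartheta(\overline H)\le3+2\delta$. ∎

**Proof of Theorem 3.3 (Universal rigidity).** A framework fails to be universally rigid exactly when some Gram matrix preserves its edge lengths and strictly increases, or strictly decreases, some squared distance. A strict inequality $y>0$ is equivalent to the existence of $z$ with $\begin{pmatrix}y&1\\1&z\end{pmatrix}\succeq0$. So universal rigidity means that polynomially many instances of SDP are all infeasible. Applying (F2) to each and combining the results gives a reduction to SDP.

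For the converse, start from an instance $A$. By (F2), Lemma 2.1 and Theorem 3.1, we obtain a partial matrix that has no completion exactly when $A$ is feasible. Its cone $\mathcal K$, defined in Lemma B.2, therefore equals $\{0\}$ exactly when $A$ is feasible.

Apply Theorem 3.1 to the system defining $\mathcal K$. This gives a partial matrix $\Sigma'_{O'}$ and a rational completion $S^0$ corresponding to $0\in\mathcal K$. Since $\mathcal K$ is a cone, $S^0$ is the only completion if and only if $A$ is feasible.

Symmetric Gaussian elimination writes $S^0=\sum_kd_k\ell_k\ell_k^T$ with rational vectors $\ell_k$ and positive rationals $d_k=\alpha_k\beta_k/\beta_k^2$, where $\alpha_k,\beta_k$ are positive integers. Every power of 2 is a sum of at most two integer squares. The binary expansion of $\alpha_k\beta_k$ therefore writes $d_k$ as a sum of polynomially many rational squares. Thus we can compute rational vectors with Gram matrix $S^0$.

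Join these points along the observed pairs, and join each of them to the origin. Frameworks with the same edge lengths correspond, up to congruence, to the completions of $\Sigma'_{O'}$. So this framework is universally rigid if and only if $A$ is feasible. ∎

### A.3 Finite sample analysis

**Proof of Lemma 4.1 (Existence criterion).**

*1 ⇒ 2.* At a maximizer, stationarity gives $(\Theta^{-1})_O=\hat\Sigma_O$.

*2 ⇒ 3.* Let $S\succ0$ be a completion. If $\Omega\succeq0$ satisfies $\Omega_{O^c}=0$ and $X\Omega=0$, then $\mathrm{tr}(S\Omega)=\mathrm{tr}(\hat\Sigma\Omega)=0$. Hence $\Omega=0$.

*3 ⇒ 1.* By compactness there is $\gamma>0$ with $\mathrm{tr}(\hat\Sigma\Theta)\ge\gamma\,\mathrm{tr}\,\Theta$ for all $\Theta\succeq0$ vanishing on $O^c$. The objective is then at most $\sum_i(\log\lambda_i-\gamma\lambda_i)$, where the $\lambda_i$ are the eigenvalues of $\Theta$. So its superlevel sets are compact subsets of the feasible set. ∎

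**Proof of Theorem 4.1 (Existence of the MLE).** A partial matrix $\Sigma_O$ has a positive definite completion if and only if there are $t\ge1$ and $S\succeq I$ with $S_O=t\Sigma_O$. Together with Lemma 4.1, this reduces both problems to SDP.

Conversely, start from an instance $A$. By (F2), Lemma 2.1 and Theorem 3.1, we obtain a partial matrix $\Sigma'_{O'}$ that has no completion exactly when $A$ is feasible. It has order $p\ge2$, unit diagonal and an observed zero. Let $(a_k,b_k)$, $k=1,\dots,r$, and $\mathcal K$ be as in Lemma B.2.

Let $Z$ be the $2r\times p$ matrix with rows $a_1^T,b_1^T,\dots,a_r^T,b_r^T$. It has rank $p$, and $2r>p$. Let the rows of $X$ be a rational basis of the orthogonal complement of the range of $Z$. Then
$$\ker X=\mathrm{range}\,Z.$$
On the $2r$ variables, let the unobserved pairs be $\{2k-1,2k\}$ for $k=1,\dots,r$. These form a perfect matching.

The matrices $\Omega\succeq0$ with $X\Omega=0$ are exactly the $ZMZ^T$ with $M\succeq0$, and $\Omega\ne0$ if and only if $M\ne0$. Moreover,
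$$(ZMZ^T)_{2k-1,2k}=a_k^TMb_k.$$
Hence $\Omega_{O^c}=0$ if and only if $M\in\mathcal K$. By Lemmas 4.1 and B.2,
$$\text{the MLE exists}\iff\mathcal K=\{0\}\iff\mathcal C(\Sigma'_{O'})=\emptyset\iff A\text{ is feasible}.$$

It remains to check the observed blocks. Suppose that $U$ contains no matched pair and that $\hat\Sigma_{UU}$ is singular. Then $\ker X$ contains a nonzero vector $Z\xi$ supported on $U$. The matrix $Z\xi\xi^TZ^T$ vanishes on the matching, so $\xi\xi^T\in\mathcal K$. By Lemma B.2, $\Sigma'_{O'}$ has a completion of rank one. All entries of a rank-one correlation matrix are $\pm1$, which contradicts the observed zero. ∎

## Appendix B: Auxiliary Results

Let $\Gamma$ have as vertices the 20 ordered pairs $(i,j)$ of distinct elements of $\{1,\dots,5\}$. Its *distinguished triangles* are the sets $\{(i,j),(j,k),(k,i)\}$ with $i,j,k$ distinct, and its edges are the edges of these triangles. Each edge lies in exactly one distinguished triangle, and each vertex has degree 6.

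The *standard vector* of $(i,j)$ is $(e_i-e_j)/\sqrt2$. Standard vectors have inner product $-\frac12$ on edges. The vector of $(1,2)$ has inner products $0,\frac12,-\frac12,-1$ with those of $(3,4),(1,3),(2,3),(2,1)$, respectively. So every link value occurs.

**Lemma B.1 (Rigidity of $\Gamma$).** *If unit vectors $\phi_{ij}$ sum to zero on every distinguished triangle, then they have the same Gram matrix as the standard vectors.*

*Proof.* Put $s_{ij}=\phi_{ij}+\phi_{ji}$. Adding the relations for the two orientations of a triple gives $s_{ij}+s_{jk}+s_{ki}=0$. For distinct $i,j,k,l$, add these identities for $ijk$ and $ijl$, and subtract those for $ikl$ and $jkl$. The result is $s_{ij}=s_{kl}$.

The graph joining disjoint pairs in a five-element set is the Petersen graph, which is connected. So all $s_{ij}$ are equal, and hence they are zero.

Put $y_5=0$ and $y_i=\phi_{i5}$ for $i\le4$. The triangles through 5 give $\phi_{ij}=y_i-y_j$. Thus $y_1,\dots,y_5$ form a regular simplex with unit edges, which determines the Gram matrix. ∎

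**Lemma B.2 (Homogenization).** *Let $\Sigma_O$ have order $p\ge2$, unit diagonal, and at least one observed off-diagonal pair. Let $(a_k,b_k)$, $k=1,\dots,r$, list the pairs*
$$(e_i-e_1,\ e_i+e_1)\quad(2\le i\le p),\qquad(e_i,\ e_j-\Sigma_{ij}e_i)\quad\big((i,j)\in O,\ i<j\big).$$
*Then $r\ge p$ and these vectors span $\mathbb R^p$. The nonzero elements of*
$$\mathcal K=\{M\succeq0:\ a_k^TMb_k=0\text{ for all }k\}$$
*are exactly the positive multiples of completions of $\Sigma_O$.*

*Proof.* The first family has $p-1$ pairs, whose vectors span $\mathbb R^p$, and the second family is nonempty. The first family of equations says that $M_{ii}=M_{11}$ for all $i$. The second says that $M_{ij}=\Sigma_{ij}M_{ii}$ on observed pairs. A nonzero positive semidefinite matrix with constant diagonal has $M_{11}>0$, and then $M/M_{11}$ is a completion. Conversely, every positive multiple of a completion satisfies both families. ∎
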